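# Nondense diagonal orbits and the set of exceptions to Cassels' problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $k\ge4$, we show that the points of $\mathrm{SL}(k,\mathbb R)/\mathrm{SL}(k,\mathbb Z)$ with nondense orbit under the positive diagonal group form a set of Hausdorff dimension exactly $(k-1)^2$. By the same method, the pairs of real numbers which fail the fully inhomogeneous form of Littlewood's conjecture form a set of Hausdorff dimension exactly one.

## 1. Introduction

### 1.1. Orbits of the diagonal group

Let $X=\mathrm{SL}(k,\mathbb R)/\mathrm{SL}(k,\mathbb Z)$ be the space of unimodular lattices in $\mathbb R^k$, and let $A$ be the positive diagonal subgroup. By ergodicity, almost every $A$-orbit is dense. Our subject is the size of the remaining set
$$\mathcal N_k=\{x\in X:\overline{Ax}\ne X\}.$$

For a one-parameter subgroup of $A$, even the bounded orbits fill a set of full Hausdorff dimension [14]. For the whole group $A$ and $k\ge3$, exceptional orbits are expected to be rare. Margulis [19] conjectured that orbit closures of such higher rank groups are homogeneous unless the action has a rank one factor. Maucourant [20] found counterexamples for proper subgroups of $A$, and Shapira [22] found them for $A$ itself; see also [17]. No classification of the nondense orbits is known.

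Two parts of $\mathcal N_k$ are understood. Lindenstrauss and Weiss [18] proved that an orbit closure containing a compact $A$-orbit is homogeneous. Einsiedler, Katok and Lindenstrauss [6] classified the $A$-ergodic measures of positive entropy, and deduced that the *bounded* orbits fill a set of dimension $k-1$. For unbounded orbits, the points avoiding a fixed open set have less than full dimension [15]. That bound depends on the open set, and so does not bound the dimension of $\mathcal N_k$.

The lattices $\Lambda'\oplus\mathbb Zce_k$, with $\Lambda'$ a lattice in $\mathbb R^{k-1}$, form a closed $A$-invariant set of dimension $(k-1)^2$. For $k\ge4$ we show that all nondense orbits together have the same dimension as this obvious family. We write $\dim_H$ and $\dim_P$ for Hausdorff and packing dimension.

**Theorem 1.1.** *For every $k\ge4$,*
$$\dim_H\mathcal N_k=\dim_P\mathcal N_k=(k-1)^2.$$
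*For $k=3$ we have $4\le\dim_H\mathcal N_3\le\dim_P\mathcal N_3\le5$.*

We do not determine the exact value for $k=3$. If the product of the coordinates does not represent zero, the bound improves to roughly half of $\dim X=k^2-1$.

**Theorem 1.2.** *Let $k\ge3$. The lattices in $\mathcal N_k$ which have no nonzero vector in any coordinate hyperplane form a set of packing dimension at most $(k-1)(k+2)/2$.*

### 1.2. Inhomogeneous Diophantine approximation

Let $\langle\cdot\rangle$ denote the distance to the nearest integer. Consider the following property of a pair $\omega\in\mathbb R^2$:
$$\liminf_{n\to\infty}n\langle n\omega_1-\gamma_1\rangle\langle n\omega_2-\gamma_2\rangle=0\quad\text{for all }\gamma_1,\gamma_2\in\mathbb R.\tag{1.1}$$

Cassels [3] asked whether any such pair exists, with $n$ allowed to have either sign. Shapira [22] showed that almost every pair has that property, and Gorodnik and Vishe [9] gave a rate. The property fails when $1,\omega_1,\omega_2$ are linearly dependent over $\mathbb Q$. The conjecture that these are the only exceptions [4, Conj. 1.3] was recently disproved by Moshchevitin [21]. We find the dimension of the full exceptional set.

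**Theorem 1.3.** *The set of $\omega\in\mathbb R^2$ for which (1.1) fails has Hausdorff and packing dimension one.*

### 1.3. Entropy and escape of mass

We follow the strategy of [6]: a large set of exceptional points produces an $A$-invariant measure of positive entropy, which measure rigidity forbids. In [6] all the orbits lie in a compact set. Here they may spend almost all of their time in the cusp, so that the limit measure vanishes.

We therefore treat one root at a time. Under the flow of the corresponding copy of $\mathrm{SL}(2,\mathbb R)$, a small ball in $X$ becomes very nearly a piece of an orbit of the root group. The kernel of the root moves this piece without distorting it. When the piece lies in a fixed compact set, measure rigidity shows that it carries almost no entropy on average. When it lies in the cusp, a height function shows that it carries at most half of the maximal entropy on average. The second step can be obstructed by rational subspaces in special position. Each such subspace imposes equations on the lattice, and a count shows that these equations make up for the loss.

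Several ingredients come from earlier work. Entropy in the cusp is studied in [5] and [12]. The height function of Section 4, and the inequality behind Lemma 4.2, are special cases of those of Benoist and Quint [1], which build on [8]. Khalil [13] used such functions to obtain the bound $1/2$ for trajectories of $\mathrm{SL}(2,\mathbb R)$-actions that diverge on average. Adding up entropies of projections scale by scale is in the spirit of Hochman and Shmerkin [10]. Proposition 8.1 is Shapira's argument [22].

# Part I. Entropy along a single root

Let $k\ge3$, $G=\mathrm{SL}(k,\mathbb R)$ and $\Gamma=\mathrm{SL}(k,\mathbb Z)$. The point $x=g\Gamma$ corresponds to the lattice $\Lambda_x=g\mathbb Z^k$. Matrices carry the maximum norm.

The packing dimension of a set is the infimum of $\sup_n\dim_{\rm box}E_n$ over its countable covers by bounded sets $E_n$, where $\dim_{\rm box}$ is the upper box dimension. It is countably stable, and it is at least the Hausdorff dimension.

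A *root* is a pair $\alpha=(i,j)$ of distinct indices. Given $\alpha$, we use the following notation:

- $u(s)=\mathrm{Id}+sE_{ij}$;
- $a_t\in A$ has entries $e^{t/2}$ at $i$, $e^{-t/2}$ at $j$, and $1$ elsewhere;
- $A_\alpha=\{b\in A:b_{ii}=b_{jj}\}$.

Then $a_tu(s)a_{-t}=u(e^ts)$, the group $A_\alpha$ commutes with $u(s)$, and $A=A_\alpha\times\{a_t\}$. The numbers $\log b_{ll}$ with $l\ne i,j$ are coordinates on $A_\alpha$. An *$L$-cube* is a closed cube of side $L$ in these coordinates.

## 2. Zero entropy, tame roots, and the dimension estimate

### 2.1. Sets of zero entropy

A closed set $Z\subset X$ has *zero entropy* if every $A$-invariant probability measure supported on $Z$ has zero entropy for all $a\in A$. The set $Z$ need not be compact or invariant.

**Proposition 2.1** ([6]). *A closed set $Z\subset X$ has zero entropy in each of the following cases.*

1. *$Z$ contains no compact $A$-orbit.*
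2. *$k=3$ and $Z\ne X$.*

*Proof.* By ergodic decomposition it suffices to consider $A$-ergodic measures. By [6, Thm. 1.3], such a measure with positive entropy is the invariant probability measure on a closed orbit of a group containing $A$. By [6, Cor. 1.4] and its proof, this orbit contains a compact $A$-orbit, and it equals $X$ when $k$ is prime. ∎

We also use a standard fact about conditional measures; see [6, §2.1] or [7, §§6–7]. If a finite $A$-invariant measure has zero entropy for all $a\in A$, then its conditional measures along every root group are trivial. Hence there is a conull set $X'$ such that
$$x\in X',\ u(s)x\in X'\quad\Longrightarrow\quad s=0.\tag{2.1}$$

### 2.2. Tame roots

Fix a root $\alpha=(i,j)$. Write $w\in\bigwedge^d\mathbb R^k$ as $w^++w^0+w^-$, where $a_t$ multiplies the three terms by $e^{t/2}$, $1$ and $e^{-t/2}$. With $|\cdot|$ the Euclidean norm, put
$$m(w)=|w^++w^-|,\qquad f(w)=|w^0|,\qquad\|w\|=\max(m(w),f(w)).$$

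We have $w^+=e_i\wedge p$ and $w^-=e_j\wedge q$, where $p$ and $q$ involve neither $e_i$ nor $e_j$. The element $u(s)$ fixes $w^0$ and replaces $(p,q)$ by $(p+sq,q)$.

Let $\mathcal W_d(x)$ be the set of nonzero products $v_1\wedge\dots\wedge v_d$ of vectors of $\Lambda_x$, with $\mathcal W_0(x)=\mathbb Z\setminus\{0\}$. Put $\mathcal W(x)=\bigcup_{0<d<k}\mathcal W_d(x)$.

**Definition 2.2.** An element $b\in A_\alpha$ is *free for $x$* if $f(bw)>1$ for every $w\in\mathcal W(x)$ with $w^+=0$.

The root $\alpha$ is *tame at $x$* if there is a closed set $Z$ of zero entropy with the following property. For every $L$ there are an $L$-cube $B$ of elements free for $x$, and a number $t_0$, such that $ba_tx\in Z$ for all $b\in B$ and $t\ge t_0$.

The main result of Part I says that a tame root contributes at most one half to the dimension.

**Theorem 2.3.** *Let $\Sigma_0$ and $\Sigma_1$ be disjoint sets of matrix positions, with $\Sigma_1$ consisting of roots. Let $E\subset G$ be bounded, and suppose that for some $C_0$,*
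$$\|g'g^{-1}-\mathrm{Id}\|\le C_0\max_{\sigma\in\Sigma_0\cup\Sigma_1}|(g'g^{-1}-\mathrm{Id})_\sigma|\qquad(g,g'\in E).\tag{2.2}$$
*If every $\alpha\in\Sigma_1$ is tame at $g\Gamma$ for every $g\in E$, then*
$$\dim_PE\le|\Sigma_0|+\tfrac12|\Sigma_1|.$$

### 2.3. Outline of the proof

Let $B\subset A_\alpha$ be a cube and let $\|D\|\le e^{-t}$ with $t\ge0$. Conjugation by $a_t$ multiplies the entry $D_\alpha$ by $e^t$, and every other entry by at most $e^{t/2}$. Therefore
$$ba_t(\mathrm{Id}+D)(ba_t)^{-1}=u(e^tD_\alpha)+O_B(e^{-t/2})\qquad(b\in B).\tag{2.3}$$

So the $\alpha$-coordinate of $E$ at scale $e^{-t}$ appears as a displacement along $u(s)$, and the displacement is the same for all $b\in B$. Section 3 controls it in the compact part of $X$, and Section 4 controls it in the cusp. Section 5 adds the estimates over all scales.

## 3. The compact case

Fix a root $\alpha$. Let $\mathcal O$ be the family of finite unions of sets from a fixed countable base for the topology of $X$.

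**Proposition 3.1.** *Let $Z$ have zero entropy, let $K\subset X$ be compact, and let $\ell,\delta,\eta>0$. There are an integer $L\ge1$ and a set $O\in\mathcal O$ disjoint from $Z$ with the following property. Let $B$ be an $L$-cube, and let $(y,P)$ be a random element of $X\times G$ such that:*

1. *$y$ and $Py$ have the same law $\nu$, and $\|(a_\ell)_*\nu-\nu\|\le1/L$ in total variation;*
2. *almost surely, $ba_ty\notin O$ for all $b\in B$ and $0\le t\le\ell$;*
3. *almost surely, $|P_\alpha|\le1$ and $\|bPb^{-1}-u(P_\alpha)\|\le1/L$ for all $b\in B$.*

*Then for some $b\in B$,*
$$\mathbb P\bigl(by\in K,\ |P_\alpha|\ge\delta\bigr)\le\eta.$$

*Proof.* Choose $O_L\in\mathcal O$ increasing to $X\setminus Z$. Suppose that for every $L$ there is a counterexample $B,y,P$ for the pair $(L,O_L)$. Choose $b\in B$ and $t\in[0,\ell]$ uniformly and independently, and put
$$y'=ba_ty,\qquad P'=ba_tP(ba_t)^{-1}.$$
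Let $\pi_L$ be the law of $(y',P')$, and let $\mu_L$ be the common law of $y'$ and $P'y'$. Pass to weak$^*$ limits $\pi$ and $\mu$ along a subsequence.

By (1) and the averaging over $b$ and $t$, we have $\|a_*\mu_L-\mu_L\|\to0$ for each $a\in A$. So $\mu$ is a finite $A$-invariant measure. By (2) it is supported on $Z$. The images of $\pi$ under $(y',P')\mapsto y'$ and $(y',P')\mapsto P'y'$ are both bounded by $\mu$.

By (3), the matrices $P'$ stay in a compact set, and $\pi$ is supported on $X\times u(\mathbb R)$. With probability at least $\eta$, the point $y'$ lies in the compact set $\bigcup_{0\le t\le\ell}a_tK$ and $|P'_\alpha|\ge\delta$. Hence
$$\pi\bigl(X\times\{u(s):|s|\ge\delta\}\bigr)\ge\eta.$$
It follows that $\mu\ne0$, and that every $\mu$-conull set contains points $x$ and $u(s)x$ with $s\ne0$. This contradicts (2.1). ∎

## 4. The cusp case

We keep the root $\alpha$ fixed. Freeness enters only through the following lemma.

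**Lemma 4.1.** *Let $B$ be a cube of elements free for $x$, and let $\lambda>0$. There is $t_0$ such that for all $t\ge t_0$, $b\in B$ and $w\in\mathcal W(x)$,*
$$\|ba_tw\|\le1\quad\Longrightarrow\quad m(ba_tw)\ge\lambda e^{-t/2}.$$

*Proof.* Suppose that $t_n\to\infty$, $b_n$ and $w_n$ violate the implication. Then
$$|w_n^+|\ll_Be^{-t_n/2},\qquad|w_n^0|\ll_B1,\qquad|w_n^-|\ll_B\lambda.$$
By discreteness, $w_n$ equals a fixed $w$ along a subsequence. Then $w^+=0$ and $f(b_nw)\le1$, contrary to freeness. ∎

### 4.1. A height function

Let $0<\theta<1$ and put $\theta_d=\theta^{d(k-d)}$. Define
$$h(x)=\sup\Bigl(\{0\}\cup\Bigl\{\log\frac{\theta_d}{m(w)}:\ 0<d<k,\ w\in\mathcal W_d(x),\ f(w)<\theta_d\Bigr\}\Bigr)\in[0,\infty].$$

By Mahler's criterion, $\{h=0\}$ is relatively compact. Since $f$ is $a_t$-invariant,
$$h(a_tx)\le h(x)+|t|/2.\tag{4.1}$$
If $0<h(x)<\infty$, the supremum is attained by a primitive $w\in\mathcal W_d(x)$ with $\|w\|<\theta_d$. We call such a $w$ a *maximizer*.

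**Lemma 4.2.** *Let $R\ge2$, and let $\theta$ be sufficiently small in terms of $R$ and $k$. Suppose that $w\in\mathcal W_d(x)$ is a maximizer, and that $\tilde w\in\mathcal W_d(x)$ is primitive with*
$$f(\tilde w)\le2\theta_d,\qquad m(\tilde w)\le R\,m(w).$$
*Then $\tilde w=\pm w$.*

*Proof.* Otherwise the corresponding subspaces meet in dimension $d-r$ for some $r\ge1$. Let $y\in\mathcal W_{d-r}(x)$ be a primitive element representing the intersection. Write $w=y\wedge v$ and $\tilde w=y\wedge\tilde v$ with $v,\tilde v\in\mathcal W_r(x)$, and put $z=y\wedge v\wedge\tilde v\in\mathcal W_{d+r}(x)$.

Comultiplication in the exterior algebra, followed by multiplication, gives a $G$-equivariant linear map
$$T\bigl((v_1\wedge\dots\wedge v_d)\otimes\tilde w\bigr)=\sum_{|S|=r}\pm\,v_{S^c}\otimes(v_S\wedge\tilde w).$$
Here $v_S$ is the product of the $v_l$ with $l\in S$. In $T(w\otimes\tilde w)$, every term in which $v_S$ contains a factor of $y$ vanishes. So
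$$T(w\otimes\tilde w)=\pm\,y\otimes z.\tag{4.2}$$

Rotations of the $(i,j)$-plane preserve $m$ and $f$. Under rotation by the angle $\phi$, the quantity $|y^+|^2$ is a nonnegative quadratic form in $(\cos\phi,\sin\phi)$ with trace $m(y)^2$. It is therefore at least $m(y)^2/8$ for at least two thirds of all angles. The same holds for $z$. After a rotation we may thus assume that $|y^+|\ge m(y)/3$ and $|z^+|\ge m(z)/3$.

Comparing the components of weights $e^t$ and $e^{t/2}$ in (4.2) gives
$$y^+\otimes z^+=\pm T(w^+\otimes\tilde w^+),$$
$$y^+\otimes z^0+y^0\otimes z^+=\pm T(w^+\otimes\tilde w^0+w^0\otimes\tilde w^+).$$
The two terms on the left of the second identity are orthogonal. Put $\rho=m(w)/\theta_d<1$. These identities and (4.2) give, with $C=C(k)$,
$$m(y)m(z)\le CR\rho^2\theta_d^2,\qquad f(y)f(z)\le CR\theta_d^2,$$
$$m(y)f(z)\le CR\rho\,\theta_d^2,\qquad f(y)m(z)\le CR\rho\,\theta_d^2.$$

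Since $w$ is a maximizer, either $f(y)\ge\theta_{d-r}$ or $m(y)\ge\rho\theta_{d-r}$. Similarly, either $f(z)\ge\theta_{d+r}$ or $m(z)\ge\rho\theta_{d+r}$. In degrees $0$ and $k$ the first alternative holds automatically. Each of the four cases yields
$$\theta^{-2r^2}=\theta_{d-r}\theta_{d+r}/\theta_d^2\le CR,$$
which is false for small $\theta$. ∎

### 4.2. Entropy and the change of height

Let $M\ge3$ be an integer and put $\ell=\log M$. Fix $\theta$ as in Lemma 4.2 with $R=4M$. We write $H$ for Shannon entropy.

**Proposition 4.3.** *Let $g$ be a random element of a finite set. To each value of $g$ attach $z_g\in G$ and $s_g\in[-1,1]$ with $0<h(z_g\Gamma)<\infty$. Suppose that for all $g,g'$, and all $w\in\mathcal W(\Gamma)$ with $\|z_gw\|\le1$,*
$$\bigl\|z_{g'}w-u\bigl(M(s_{g'}-s_g)\bigr)z_gw\bigr\|\le M^{-2}m(z_gw).\tag{4.3}$$
*Then the random variable $\xi=\lfloor Ms_g\rfloor$ satisfies*
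$$H(\xi)+\mathbb E\bigl[h(z_g\Gamma)-h(a_{-\ell}z_g\Gamma)\bigr]\le\ell/2+\log\ell+O_k(1).$$

*Proof.* For each $g$ choose $w_g\in\mathcal W(\Gamma)$ such that $z_gw_g$ is a maximizer, and put $m_g=m(z_gw_g)$. Fix a degree $d$, and consider only those $g$ for which $w_g$ has degree $d$. Among them choose $g_0$ with $m_{g_0}$ minimal, and put $w=w_{g_0}$.

Applying (4.3) from $g_0$ to $g$ gives
$$f(z_gw)\le2\theta_d,\qquad m(z_gw)\le(2M+2)m_{g_0}\le4Mm_g.$$
By Lemma 4.2, $w_g=\pm w$.

Write $(z_gw)^+=e_i\wedge p_g$ and $(z_gw)^-=e_j\wedge q_g$. By (4.3) again,
$$|p_g-p_{g_0}-M(s_g-s_{g_0})q_{g_0}|\le M^{-2}m_{g_0},\qquad|q_g-q_{g_0}|\le M^{-2}m_{g_0}.$$
As $m_{g_0}\le m_g$, the first inequality implies $(1+M|s_g-s_{g_0}|)\,|q_{g_0}|\le4m_g$.

Let $\Delta_g=h(z_g\Gamma)-h(a_{-\ell}z_g\Gamma)$. The element $a_{-\ell}z_gw$ is admissible in the definition of $h(a_{-\ell}z_g\Gamma)$. Hence
$$e^{\Delta_g}\le\frac{m(a_{-\ell}z_gw)}{m_g}\le M^{-1/2}+M^{1/2}\frac{|q_g|}{m_g}\ll\frac{M^{1/2}}{1+|\xi-\xi_d|},$$
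where $\xi_d=\lfloor Ms_{g_0}\rfloor$. In the last step we used $|\xi-\xi_d|\le2M$.

Adding these bounds over the degrees that occur gives $e^{\Delta_g}\le\psi(\xi)$ for all $g$, where
$$\sum_{|\xi|\le M}\psi(\xi)\ll_kM^{1/2}\log M.$$
By Jensen's inequality, $H(\xi)+\mathbb E\log\psi(\xi)\le\log\sum_\xi\psi(\xi)$. This proves the proposition. ∎

## 5. Conclusion of the proof of Theorem 2.3

Fix a large integer $M$ and put $\ell=\log M$. Implied constants without subscripts depend only on $k$ and $E$. In particular, they do not depend on $M$.

### 5.1. A countable decomposition

For each $\alpha\in\Sigma_1$, take the height $h$ of Section 4.2 and the compact set
$$K=\{P\in G:\|P\|\le2\}\,a_{-\ell}\,\overline{\{h=0\}}.$$

For $g\in E$, apply Proposition 3.1 with $\delta=1/M$ and $\eta=1/\ell$ to the set $Z$ provided by the tameness of $\alpha$ at $g\Gamma$. This gives $L$ and $O$. Next choose an $L$-cube $B$ with integer vertices as in Definition 2.2.

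Let $\lambda=\lambda(B,M)\ge1$ be a constant to be specified in Section 5.3. By Lemma 4.1, we can choose $n_0\ge1$ such that for all $t\ge n_0\ell$, $b\in B$ and $w\in\mathcal W(\Gamma)$,
$$ba_tg\Gamma\notin O,\tag{5.1}$$
$$\|ba_tgw\|\le1\quad\Longrightarrow\quad m(ba_tgw)\ge\lambda e^{-t/2}.\tag{5.2}$$
Increase $n_0$ so that the error term in (2.3) is at most $1/L$ for $t\ge n_0\ell$, and so that one $n_0$ serves every $\alpha\in\Sigma_1$.

The data $n_0$ and $(L,O,B)_{\alpha\in\Sigma_1}$ take only countably many values. Let $E'\subset E$ be a set on which they are constant. Since $M$ is arbitrary, it suffices to prove that
$$\dim_{\rm box}E'\le|\Sigma_0|+\tfrac12|\Sigma_1|+O\Bigl(\frac{\log\ell}{\ell}\Bigr).\tag{5.3}$$

### 5.2. Separating the coordinates

Let $\mathcal Q_n$ be the nested grid partitions of matrix space into cells of side $cM^{-n}$. Here $c=c(E)$ is chosen so that any $g,g'\in E$ in one cell satisfy $\|g'g^{-1}-\mathrm{Id}\|\le M^{-n}$.

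For large $N$, let $F\subset E'$ contain one point from each cell of $\mathcal Q_N$ which meets $E'$. Let $g$ be uniformly distributed on $F$. From now on we regard each $\mathcal Q_n$ as a partition of $F$. Then
$$\log|F|=H(\mathcal Q_{n_0})+\sum_{n=n_0}^{N-1}H(\mathcal Q_{n+1}\mid\mathcal Q_n).\tag{5.4}$$

Choose a point $g_Q$ in each $Q\in\mathcal Q_n$. For $g\in Q$ and a matrix position $\sigma$, put
$$s_\sigma(g)=M^n(gg_Q^{-1}-\mathrm{Id})_\sigma\in[-1,1],\qquad\xi_{\sigma,n}=\lfloor Ms_\sigma(g)\rfloor.$$
For $g,g'\in Q$ we have
$$M^n(g'g^{-1}-\mathrm{Id})_\sigma=s_\sigma(g')-s_\sigma(g)+O(M^{-n}).\tag{5.5}$$

By (2.2), the cell $Q$ and the values $\xi_{\sigma,n}$ for $\sigma\in\Sigma_0\cup\Sigma_1$ confine $g$ to $O(1)$ cells of $\mathcal Q_{n+1}$. Hence
$$H(\mathcal Q_{n+1}\mid\mathcal Q_n)\le\sum_{\sigma\in\Sigma_0\cup\Sigma_1}H(\xi_{\sigma,n}\mid\mathcal Q_n)+O(1).\tag{5.6}$$

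Each term with $\sigma\in\Sigma_0$ is at most $\ell+O(1)$. So (5.3) follows from (5.4) and (5.6), on dividing by $N\ell$, once we show for each $\alpha\in\Sigma_1$ that
$$\sum_{n=n_0}^{N-1}H(\xi_{\alpha,n}\mid\mathcal Q_n)\le N\bigl(\ell/2+O(\log\ell)\bigr)+n_0\ell/2.\tag{5.7}$$

### 5.3. The contribution of a tame root

Fix $\alpha\in\Sigma_1$. Choose $n$ uniformly in $\{n_0,\dots,N-1\}$, independently of $g$. Then choose $g'$ uniformly in the cell of $\mathcal Q_n$ containing $g$. Put
$$y=a_{n\ell}g\Gamma,\qquad P=a_{n\ell}\,g'g^{-1}a_{-n\ell}.$$

For large $N$, this pair satisfies condition (1) of Proposition 3.1. Conditions (2) and (3) follow from (5.1) and (2.3). We can therefore fix $b\in B$ with
$$\mathbb P\bigl(by\in K,\ |P_\alpha|\ge1/M\bigr)\le1/\ell.\tag{5.8}$$

Put $h_n(g)=h(ba_{n\ell}g\Gamma)$. By (5.2), we have $0\le h_n\le n\ell/2$ for $n\ge n_0$. Call $Q\in\mathcal Q_n$ *low* if $h_{n+1}$ vanishes somewhere on $Q$, and *high* otherwise. We estimate
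$$S(Q)=H(\xi_{\alpha,n}\mid Q)+\mathbb E[h_{n+1}-h_n\mid Q].$$

*Low cells.* By (2.3) and the definition of $K$, we have $ba_{n\ell}g\Gamma\in K$ for every $g\in Q$. Let $p_Q$ be the probability that $|P_\alpha|\ge1/M$, given $n$ and $Q$. For some fixed $g'\in Q$, this event holds for a proportion at most $p_Q$ of the points $g\in Q$. On the remaining points, $\xi_{\alpha,n}$ takes $O(1)$ values by (5.5). Together with (4.1), this gives
$$S(Q)\le\ell/2+p_Q\,\ell+O(1).$$

*High cells.* Put $z_g=ba_{(n+1)\ell}g$ and $s_g=s_\alpha(g)$. By (2.3) and (5.5),
$$z_{g'}z_g^{-1}=u\bigl(M(s_{g'}-s_g)\bigr)+O_{B,M}(M^{-n/2}).$$
If $\|z_gw\|\le1$, the left side of (4.3) is therefore $O_{B,M}(M^{-n/2})$. By (5.2), the right side is at least $\lambda M^{-5/2}M^{-n/2}$. We choose $\lambda(B,M)$ large enough that (4.3) holds. Proposition 4.3 then gives
$$S(Q)\le\ell/2+\log\ell+O(1).$$

Now average over $Q$ and sum over $n$. By (5.8), the terms $p_Q\ell$ from the low cells contribute at most $N$ in total. The changes of height telescope to $\mathbb E[h_N-h_{n_0}]\ge-n_0\ell/2$. This proves (5.7), and with it Theorem 2.3. ∎

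# Part II. Nondense orbits and the exceptions to Cassels' problem

## 6. Lattice vectors in coordinate hyperplanes

Fix $x\in X$. Let $\Lambda=\Lambda_x$, and let $\Lambda^*$ be the dual lattice. Define
$$I=\{i:v_i=0\text{ for some nonzero }v\in\Lambda\},$$
$$J=\{j:v^*_j=0\text{ for some nonzero }v^*\in\Lambda^*\}.$$

We first show that only the roots in $I\times J$ can lack large cubes of free elements.

**Lemma 6.1.** *Let $\alpha=(i,j)$ and $b\in A_\alpha$.*

1. *If $j\notin J$, then $b$ is free for $x$ whenever all $b_{ll}$ with $l\ne i,j$ are sufficiently large.*
2. *If $i\notin I$, then $b$ is free for $x$ whenever all these entries are sufficiently small.*

*Proof.* Assume $j\notin J$. Then no proper $\Lambda$-rational subspace contains $e_j$. So the projection $\operatorname{pr}$ which deletes the $j$th coordinate is injective on every such subspace.

Let $w\in\mathcal W(x)$ represent the subspace $W$. If the $i$th coordinate does not vanish on $W$, it can be completed to a basis of the dual of $W$ by coordinates other than the $j$th. In that case $w^+\ne0$.

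Thus $w^+=0$ forces $W$ to lie in $V=\operatorname{span}\{v\in\Lambda:v_i=0\}$, and then $w^0=\operatorname{pr}(w)$. Since $\operatorname{pr}$ is injective on $V$, the norms $|w^0|$ of these elements have a positive lower bound. These $w^0$ involve only the $e_l$ with $l\ne i,j$, and (1) follows.

Passing to the dual lattice interchanges $I$ and $J$, replaces $(i,j)$ by $(j,i)$, and replaces $b$ by $b^{-1}$. The Hodge star identifies the corresponding sets $\mathcal W$, and it preserves norms and weight decompositions. So (2) follows from (1). ∎

Next we count the equations imposed by $I$ and $J$. In the space of matrices with zero diagonal, let $\mathfrak t$ be the orthogonal complement of all the matrices
$$e_iv^T\quad(v\in\Lambda,\ v_i=0),\qquad v^*e_j^T\quad(v^*\in\Lambda^*,\ v_j^*=0).\tag{6.1}$$
Let $\mathfrak t_0\subset\mathfrak t$ consist of the matrices supported on $I\times J$.

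**Lemma 6.2.** *We have*
$$\tfrac12(\dim\mathfrak t+\dim\mathfrak t_0)\le\begin{cases}(k-1)(k-2)&\text{if }k\ge4,\\3&\text{if }k=3.\end{cases}$$

*Proof.* Let $c\le c_0$ be the codimensions of $\mathfrak t$ and $\mathfrak t_0$ among the matrices with zero diagonal. We must show that
$$c+c_0\ge(k-1)\min(k,4).\tag{6.2}$$
This certainly holds if $c\ge2k-2$.

For each $i\in I$ choose one nonzero matrix $R_i=e_iv^T$ from (6.1). For each $j\in J$ choose one nonzero matrix $C_j=v^*e_j^T$. Put
$$\mathcal M=\operatorname{span}(R_i)\cap\operatorname{span}(C_j),\qquad r=\dim\mathcal M.$$
Then
$$c\ge|I|+|J|-r.\tag{6.3}$$

We claim that each of $\Lambda$ and $\Lambda^*$ contains $r$ nonzero vectors with pairwise disjoint supports. To $Y\in\mathcal M$ attach the bipartite graph whose vertices are its nonzero rows and columns, and whose edges are its nonzero entries. The restriction of $Y$ to a connected component again lies in $\mathcal M$. So $\mathcal M$ has a basis of connected elements.

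In an element of $\mathcal M$, a given row or column either vanishes or has a prescribed support. Suppose that two connected elements share a nonzero row or column, and take the linear combination which kills it. The vanishing propagates along the edges of both graphs, so the combination is zero. Thus distinct basis elements share no nonzero row or column. Taking one row and one column from each proves the claim.

*Case $r\ge3$.* Three lattice vectors with disjoint supports have at least $2k$ zero coordinates in total. The corresponding matrices in (6.1) are linearly independent, so $c\ge2k$.

*Case $r=2$.* Every index lies in both $I$ and $J$, so $c\ge2k-2$ by (6.3).

*Case $r\le1$.* By duality we may assume that $n=|J|\le|I|$. If $n=k$, then (6.3) gives $c\ge2k-1$. If $n=0$, then $c_0=k(k-1)$. So suppose that $1\le n\le k-1$.

The space $\mathfrak t_0$ is orthogonal to the $E_{ij}$ with $j\notin J$ and $i\ne j$, and to the $C_j$ with $j\in J$. Therefore
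$$c_0\ge(k-n)(k-1)+n.\tag{6.4}$$

If $|I|>n$, then $c\ge2n$. If $|I|=n$, then $c\ge2n-1$, and (6.4) improves by one. Indeed, since $k\ge3$, we can then choose $i\notin I$ and $j\in J$ with $i\ne j$. The matrix $E_{ij}$ is orthogonal to $\mathfrak t_0$. It is not proportional to $C_j$, for otherwise the $i$th coordinate hyperplane would be rational and $i$ would lie in $I$.

In both situations,
$$c+c_0\ge(k-n)(k-1)+3n=k(k-1)-n(k-4).$$
For $k\ge4$ this is at least $4(k-1)$, and for $k=3$ it is at least $6$. This proves (6.2). ∎

## 7. Dimension of the set of points with nondense orbits

*Proof of Theorem 1.1.* The lattices $\Lambda'\oplus\mathbb Zce_k$ form an orbit of a group of dimension $(k-1)^2$ which contains $A$. They are characterized by the existence of $v\in\Lambda\cap\mathbb Re_k$ and $v^*\in\Lambda^*\cap\mathbb Re_k$ with $v\cdot v^*=1$. On a compact subset of $X$, both $|v|$ and $|v^*|$ are bounded below, hence also above. So this orbit is closed and is contained in $\mathcal N_k$. This proves the lower bounds.

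For the upper bounds we distinguish two kinds of points $x\in\mathcal N_k$.

*First suppose that $\overline{Ax}$ contains a compact $A$-orbit.* By [18, Thm. 1.1], $\overline{Ax}$ then lies in a single orbit of a group which, after a permutation of coordinates, is block diagonal with $d\ge2$ blocks of equal size. Its dimension is
$$k^2/d-1\le k^2/2-1\le(k-1)^2.$$
There are finitely many such groups. There are only countably many compact $A$-orbits, since each is determined, up to finitely many choices, by an element of $\Gamma$ with distinct eigenvalues. So the points of this kind form a set of packing dimension at most $k^2/2-1$.

*Now suppose that $\overline{Ax}$ contains no compact $A$-orbit.* By Proposition 2.1, $Z=\overline{Ax}$ has zero entropy. By Lemma 6.1, every root outside $I\times J$ is tame at $x$.

Choose a maximal set $\Sigma_1$ of roots outside $I\times J$ whose coordinate functions are linearly independent on $\mathfrak t$. Then $|\Sigma_1|=\dim\mathfrak t-\dim\mathfrak t_0$. Complete these functions to a coordinate system on $\mathfrak t$ using $\dim\mathfrak t_0$ further roots. Let $\Sigma_0$ consist of these further roots and the first $k-1$ diagonal positions. Thus
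$$|\Sigma_0|+\tfrac12|\Sigma_1|=k-1+\tfrac12(\dim\mathfrak t+\dim\mathfrak t_0).\tag{7.1}$$

It remains to arrange (2.2). Write $x=g\Gamma$. The space $\mathfrak t$ is cut out by finitely many linear forms
$$D\mapsto(Dg\mathbf p)_i,\qquad D\mapsto(\mathbf q^Tg^{-1}D)_j,\tag{7.2}$$
where $\mathbf p,\mathbf q\in\mathbb Z^k$, $(g\mathbf p)_i=0$ and $(\mathbf q^Tg^{-1})_j=0$. These forms do not involve the diagonal of $D$. Hence, for some integer $C$, every matrix $D$ has norm at most $C$ times the largest absolute value of the forms (7.2), of $\operatorname{tr}D$, and of its entries at $\Sigma_0\cup\Sigma_1$.

Group the matrices $g$ according to the chosen pairs $(\mathbf p,i)$ and $(\mathbf q,j)$, the sets $\Sigma_0$ and $\Sigma_1$, the constant $C$, and an integer bound for $\|g\|$. There are countably many classes.

Let $g,g'$ be nearby points of one class, and put $D=g'g^{-1}-\mathrm{Id}$. The forms of the first type in (7.2) vanish at $D$. The forms of the second type, and the trace, are $O(\|D\|^2)$. So (2.2) holds on every subset of the class of sufficiently small diameter.

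By Theorem 2.3, each class has packing dimension at most (7.1). By Lemma 6.2, this is at most $(k-1)^2$ for $k\ge4$, and at most $5$ for $k=3$. ∎

*Proof of Theorem 1.2.* Here $I=\emptyset$, so $\mathfrak t_0=0$. The quantity (7.1) is therefore at most
$$k-1+\frac{k(k-1)}2=\frac{(k-1)(k+2)}2.$$
This also exceeds the bound $k^2/2-1$ for the points of the first kind. ∎

## 8. The set of exceptions to Cassels' problem

Let $k=3$, and put
$$g_\omega=\begin{pmatrix}1&0&0\\\omega_1&1&0\\\omega_2&0&1\end{pmatrix},\qquad a(r,s)=\operatorname{diag}(e^{-r-s},e^r,e^s).$$
Let $\Omega_\omega\subset X$ be the set of limit points of $a(r,s)g_\omega\Gamma$ as $\min(r,s)\to\infty$.

The next proposition is essentially due to Shapira [22]. We give the argument because (1.1) uses only positive $n$.

**Proposition 8.1.** *If $\Omega_\omega=X$, then (1.1) holds.*

*Proof.* Suppose that the lower limit in (1.1) exceeds $\varepsilon>0$ for some $\gamma_1,\gamma_2$. A *grid* is a translate of a unimodular lattice. The grids form a torus bundle over $X$. Let $\mathcal Z$ be the closed $A$-invariant set of grids which miss the open set
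$$S=\{v\in\mathbb R^3:v_1>0,\ |v_1v_2v_3|<\varepsilon\}.$$
Every limit of the grids $a(r,s)\bigl(g_\omega\mathbb Z^3-(0,\gamma_1,\gamma_2)\bigr)$, as $\min(r,s)\to\infty$, belongs to $\mathcal Z$. Since the fibers are compact, $\mathcal Z$ projects onto $\Omega_\omega=X$.

Let $\Lambda_0$ be the unimodular lattice obtained by scaling the ring of integers of a totally real cubic field. The totally positive units give a lattice $\Delta<A$ which preserves $\Lambda_0$. By Berend's theorem [2], every proper closed $\Delta$-invariant subset of $\mathbb R^3/\Lambda_0$ is finite. So the fiber $\mathcal Z_0$ of $\mathcal Z$ over $\Lambda_0$ is finite. After passing to a subgroup of finite index, we may assume that $\Delta$ fixes $\mathcal Z_0$ pointwise.

Let $u(s)=\mathrm{Id}+sE_{21}$. Since $\mathcal Z$ projects onto $X$, there are $y\in\mathcal Z_0$, numbers $s_n\downarrow0$ and vectors $z_n\to0$ with
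$$u(s_n)(y+z_n)\in\mathcal Z.$$

We claim that $z_n=0$ for large $n$. Otherwise some fixed coordinate of $z_n$ is nonzero infinitely often. Choose $a\in\Delta$ which expands this coordinate and has $a_{22}<a_{11}$. Given a small $\rho>0$, apply to $u(s_n)(y+z_n)$ the first power of $a$ which brings $z_n$ to length at least $\rho$. Conjugation by $a$ contracts $u(s_n)$. So in the limit we obtain $y+z\in\mathcal Z_0$ with $\rho\le|z|\le\|a\|\rho$. As $\rho$ is arbitrarily small, this contradicts the finiteness of $\mathcal Z_0$.

Thus $u(s)y\in\mathcal Z$ for some $s>0$. The homomorphism $a\mapsto a_{22}/a_{11}$ is injective on $\Delta\cong\mathbb Z^2$, so its image is dense in $\mathbb R_{>0}$. Hence $u(s)y\in\mathcal Z$ for all $s>0$.

Finally, choose $v\in y$ with $v_1>0>v_2$, and put $s=-v_2/v_1$. Then $u(s)v\in S$, a contradiction. ∎

*Proof of Theorem 1.3.* If $\omega_1=0$ and $\omega_2$ is badly approximable, then (1.1) fails with $(\gamma_1,\gamma_2)=(1/2,0)$. By Jarník's theorem [11], these pairs form a set of Hausdorff dimension one. This is the lower bound.

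The pairs for which $1,\omega_1,\omega_2$ are linearly dependent over $\mathbb Q$ lie on countably many lines. Let $\omega$ be any other exception. The vectors of the lattice dual to $g_\omega\mathbb Z^3$ are
$$(n_0-n_1\omega_1-n_2\omega_2,\ n_1,\ n_2),\qquad n_0,n_1,n_2\in\mathbb Z.$$
Hence $1\notin J$.

By Proposition 8.1, $\Omega_\omega\ne X$. So there are a proper closed set $Z\subset X$ and a number $r_0$ such that $a(r,s)g_\omega\Gamma\in Z$ whenever $r,s\ge r_0$. By Proposition 2.1, $Z$ has zero entropy.

Take $\alpha=(2,1)$, and let $b\in A_\alpha$ have $b_{33}=e^s$. By Lemma 6.1, $b$ is free for $g_\omega\Gamma$ for all large $s$. Moreover,
$$ba_t=a\bigl((t-s)/2,\,s\bigr).$$
Therefore $(2,1)$ is tame at $g_\omega\Gamma$. By symmetry, so is $(3,1)$.

Since $g_{\omega'}g_\omega^{-1}=g_{\omega'-\omega}$, condition (2.2) holds with $\Sigma_0=\emptyset$ and $\Sigma_1=\{(2,1),(3,1)\}$. By Theorem 2.3, every bounded set of these exceptions has packing dimension at most $\frac12+\frac12=1$. ∎
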